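\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\Lim}{Lim}

\title{Local and global retracts in metric and Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
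We strengthen the theorem of Quilis and Rueda Zoca on the existence of almost isometric local retracts. Every infinite subset of a metric space lies in a set $S$ of the same density such that, for every finite set $E$, there is a $(3+\eps)$-Lipschitz retraction from $S\cup E$ onto $S$ which is almost isometric on $E$. The constant $3$ is optimal, and there are versions for infinite sets $E$. We then show that the global version fails even in Banach spaces: for every infinite cardinal $\kappa$ there is a Banach space with a separable subspace which lies in no uniform retract of density at most $\kappa$. In particular, there are Lipschitz-free spaces without the separable complementation property.
\end{abstract}

\maketitle

\section{Introduction}

A standard way of studying a non-separable Banach space is to exhaust it by smaller complemented subspaces. A Banach space has the \emph{separable complementation property} (SCP) if each of its separable subspaces lies in a separable complemented one. Classical spaces such as $\ell_\infty$ fail this property, and there are two natural ways of weakening it. One may ask for the projections to exist only locally, or one may allow them to be non-linear.

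The first way always succeeds. By a theorem of Heinrich and Mankiewicz \cite{HM} (see also Sims and Yost \cite{SY}), every subspace of a Banach space lies in a locally complemented subspace of the same density. Abrahamsen \cite{Abr} showed that the latter can be taken to be an almost isometric ideal, and H\'ajek and Quilis \cite{HQ1} obtained a version of the Heinrich--Mankiewicz theorem for Lipschitz-free spaces. Quilis and Rueda Zoca found the metric statement behind that version \cite[Theorem 5.5]{QR}: every infinite subset $N$ of a metric space $M$ lies in an \emph{almost isometric local retract} $S$ with $\dens(S)=\dens(N)$. This means that every finite set $E\subseteq M$ can be sent almost isometrically into $S$ without moving $E\cap S$. Candido, C\'uth and Smetana \cite[Theorem B]{CCS} then showed that such sets $S$ can be chosen from a family which is stable under closures of directed unions.

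The second way fails for general metric spaces, which may have no non-trivial separable Lipschitz retracts \cite{HQ1,HQ2}. Those examples do not decide the following two questions, which to our knowledge have remained open (see \cite{HQ1} and \cite[Section 5]{GMQ}).
\begin{enumerate}
\item[(Q1)] Does every separable subspace of a Banach space lie in a separable Lipschitz retract?
\item[(Q2)] Does every Lipschitz-free space have the SCP?
\end{enumerate}
Both answers would be positive if every separable Banach space were a Lipschitz retract of its bidual, a problem going back to Lindenstrauss \cite{Lin}. Kalton \cite{K11} found a non-separable space which is not even a uniform retract of its bidual, and Su\'arez \cite{Sua} has recently found separable ones. These results concern the position of one given subspace, whereas in (Q1) and (Q2) the subspace may be enlarged at will.

The aim of this paper is to find out how close to a true retract the set $S$ of \cite[Theorem 5.5]{QR} can be taken. We prove in Theorem \ref{thm:positive} that the almost isometries $E\to S$ can be chosen to be restrictions of $(3+\eps)$-Lipschitz retractions from the whole of $S\cup E$ onto $S$, whatever the size of the finite set $E$. Moreover, $\F(S)$ is complemented in $\F(S\cup K)$ for every compact set $K$ whose free space has the bounded approximation property. If we allow $S$ to have density $\dens(N)^\mu$, then all sets $E$ of infinite cardinality $\mu$ can be retracted, and isometrically so. Example \ref{ex:sharp} shows that the constant $3$ and, for $\mu\leq\dens(N)$, the cardinal $\dens(N)^\mu$ are optimal.

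The statement one would really like is that $S$ can be a retract of $M$ when $M$ is a Banach space. Our main result, Theorem \ref{thm:uniform}, disproves this for every density and every modulus of continuity. For each infinite cardinal $\kappa$ we construct a Banach space $Y$ of density $\kappa^+$ and a separable subspace $N$ such that every uniformly continuous map $B_Y\to Y$ which fixes $B_N$ has range of density $\kappa^+$. Hence (Q1) and (Q2) have negative answers. In Theorem \ref{thm:compact} we show that a Lipschitz obstruction may already occur on compact sets, with $N$ a convergent sequence. Thus the approximation property cannot be removed from Theorem \ref{thm:positive}.

Both counterexamples are obtained in the last section from one construction, in which pieces of a separable space are amalgamated along a tree of large rank without infinite branches. Several ingredients are borrowed. Iterated amalgamation is familiar from the work of Bourgain and Pisier \cite{BP}, and the use of ranks follows Bourgain \cite{Bou}. The invariant in Theorem \ref{thm:uniform} is a form of Kalton's property $\mathcal Q$ \cite{K07}. The subspace $N$ there is modelled on the renormings of Benyamini \cite{Ben} used in \cite{K11}, and the idea of combining these with property $\mathcal Q$ is taken from Su\'arez \cite{Sua}. The new point is that the invariant survives amalgamation along trees of arbitrary rank with no loss in the constant.

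\section{Notation and preliminary results}

Banach spaces are real, subspaces of Banach spaces are closed and linear, and operators are bounded and linear. We write $B_X$ for the closed unit ball of $X$ and $\dens(M)$ for the density character of $M$. A map \emph{fixes} a set if it fixes each of its points. A subset $S$ of $M$ is a \emph{Lipschitz} (\emph{uniform}) \emph{retract} of $M$ if some Lipschitz (uniformly continuous) map $M\to S$ fixes $S$.

A map $r$ is an \emph{$\eps$-almost isometry} if $(1-\eps)d(x,y)\leq d(r(x),r(y))\leq(1+\eps)d(x,y)$ for all $x,y$. Following \cite{QR}, a set $S\subseteq M$ is an \emph{ai-local retract} of $M$ if for every finite $E\subseteq M$ and every $\eps>0$ some $\eps$-almost isometry $E\to S$ fixes $E\cap S$.

\begin{theorem}[{\cite[Theorem 5.5]{QR}, \cite[Theorem B]{CCS}}]\label{thm:QR}
Every infinite subset $N$ of a metric space $M$ is contained in a closed ai-local retract $S$ of $M$ with $\dens(S)=\dens(N)$.
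\end{theorem}

We denote by $\F(M)$ the Lipschitz-free space of a pointed metric space $M$, and by $\delta\colon M\to\F(M)$ the canonical isometry (see \cite{GK}). Every Lipschitz map from $M$ into a Banach space which vanishes at the base point extends through $\delta$ to an operator on $\F(M)$, whose norm is the Lipschitz constant of the map. If $S\subseteq M$ contains the base point, then $\F(S)$ is a subspace of $\F(M)$. For a Banach space $Y$, the \emph{barycentre map} $\beta\colon\F(Y)\to Y$ is the operator with $\beta\circ\delta=\mathrm{Id}_Y$.

A Banach space has the \emph{$\lambda$-bounded approximation property} ($\lambda$-BAP) if its identity can be approximated, uniformly on compact sets, by finite-rank operators of norm at most $\lambda$. It has the \emph{Schur property} if its weakly null sequences are norm null. This property is stable under $\ell_1$-sums, and every operator from a reflexive space into a Schur space is compact.

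The next two results will only be needed for Theorem \ref{thm:compact}.

\begin{theorem}[{Szankowski \cite{Sza}; see \cite[Theorem 1.g.4]{LT}}]\label{thm:Sz}
For $1<p<2$, the space $\ell_p$ has a subspace whose identity cannot be approximated, uniformly on compact sets, by compact operators.
\end{theorem}

The second one is the averaging argument of Godefroy and Kalton \cite[Theorem 3.1]{GK}, which was applied to compact convex sets by Godefroy and Ozawa \cite{GO}. We include the proof because we need an explicit estimate.

\begin{lemma}\label{lem:GK}
Let $(w_i)$ be a linearly independent sequence in a Banach space with $\sum_i\|w_i\|<\infty$, and put $C_n=\{\sum_{i\leq n}a_iw_i: 0\leq a_i\leq1\}$. Let $h$ be an $L$-Lipschitz map from $\bigcup_nC_n$ into a Banach space $Z$. Then there is an operator $T\colon\overline{\spn}\{w_i:i\in\N\}\to Z$ with $\|T\|\leq L$ such that, whenever $i\leq n$, the vector $Tw_i$ is within distance $2L\sum_{l>n}\|w_l\|$ of the closed convex hull of
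\[
\{h(w+w_i)-h(w): w,\,w+w_i\in C_n\}.
\]
\end{lemma}

\begin{proof}
Define a linear map $T_n$ on $\spn\{w_1,\dots,w_n\}$ by
\[
T_nw_i=\int_{[0,1]^n}\Big[h\Big(w_i+\sum_{l\leq n,\,l\neq i}a_lw_l\Big)-h\Big(\sum_{l\leq n,\,l\neq i}a_lw_l\Big)\Big]\,da .
\]
Given $z^*\in B_{Z^*}$, the theorems of Rademacher and Fubini show that $z^*\circ T_n$ is the average over $C_n$ of the differential of $z^*\circ h$. Hence $\|T_n\|\leq L$. For $i\leq n<m$ we have $\|T_mw_i-T_nw_i\|\leq 2L\sum_{l>n}\|w_l\|$. So $(T_n)$ converges pointwise on $\spn\{w_i:i\in\N\}$, and its limit extends to the required operator.
\end{proof}

\section{Retractions onto ai-local retracts}

Retracting $S\cup E$ onto an arbitrary set $S$ may require the Lipschitz constant $|E|+1$, as the subsets $S=\{0,n+1\}$ and $E=\{1,\dots,n\}$ of the line show. For ai-local retracts the dependence on $E$ disappears, thanks to the following nearest point estimate.

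\begin{lemma}\label{lem:three}
Let $S,E\subseteq M$ and $\eta\geq0$. Suppose that $d(x,E\cap S)\leq(1+\eta)d(x,S)$ for all $x\in E$, and that $r\colon E\to S$ is $(1+\eta)$-Lipschitz and fixes $E\cap S$. Then the extension of $r$ by the identity of $S$ has Lipschitz constant at most $1+(2+\eta)(1+\eta)$.
\end{lemma}

\begin{proof}
Let $x\in E$ and $s\in S$. For every $p\in E\cap S$,
\[
d(r(x),s)\leq d(r(x),r(p))+d(p,x)+d(x,s)\leq(2+\eta)d(x,p)+d(x,s).
\]
Take the infimum over $p$ and use $d(x,S)\leq d(x,s)$.
\end{proof}

\begin{proposition}\label{prop:upgrade}
Let $S$ be a closed ai-local retract of $M$ containing the base point, and let $\eps>0$.
\begin{enumerate}
\item[(a)] For every finite set $E\subseteq M$ there is a $(3+\eps)$-Lipschitz retraction from $S\cup E$ onto $S$ whose restriction to $E$ is an $\eps$-almost isometry.
\item[(b)] For every compact set $K\subseteq M$ such that $\F(K)$ has the $\lambda$-BAP there is a projection from $\F(S\cup K)$ onto $\F(S)$ of norm at most $\max\{3,\lambda\}+\eps$.
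\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\eta>0$. Since $S$ is closed, we can add to $E$, for each $x\in E\setminus S$, a point of $S$ within distance $(1+\eta)d(x,S)$ of $x$. Take an $\eta$-almost isometry from the enlarged set into $S$ which fixes its points in $S$. For small $\eta$, Lemma \ref{lem:three} gives the conclusion.

(b) We may assume that $\eps\leq1$, and it suffices to obtain the bound $\max\{3,\lambda\}+2\eps$.

\textbf{Step 1:} For every $\eta>0$ there is a $(\lambda+\eps)$-Lipschitz map $g\colon K\to\F(S)$ such that
\begin{equation}\label{eq:near}
\|g(x)-\delta(s)\|\leq(3+\eps)d(x,s)+\eta\qquad(x\in K,\ s\in S).
\end{equation}

Let $\theta>0$. Finitely supported elements are dense in $\F(K)$. Hence there are a finite set $F\subseteq K$, containing the base point of $K$, and an operator $T\colon\F(K)\to\F(F)$ with $\|T\|\leq\lambda+\theta$ and $\|T\delta(x)-\delta(x)\|\leq\theta$ for all $x\in K$. We may assume that $F$ is $\theta$-dense in $K$. Let $r\colon S\cup F\to S$ be given by (a) with $\theta$ in place of $\eps$. There is a $(1+\theta)$-Lipschitz affine map $R\colon\F(F)\to\F(S)$ with $R(\delta(x))=\delta(r(x))$ for $x\in F$. The map $g=R\circ T\circ\delta$ is $(1+\theta)(\lambda+\theta)$-Lipschitz. Given $x\in K$, choose $x'\in F$ with $d(x,x')\leq\theta$. Then, for $s\in S$,
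\[
\|g(x)-\delta(s)\|\leq\|g(x)-\delta(r(x'))\|+d(r(x'),s)\leq2\theta(1+\theta)+(3+\theta)(d(x,s)+\theta).
\]
It is now enough to take $\theta$ small.

\textbf{Step 2:} We glue these maps according to the distance to $S$.

Put $b=e^{10/\eps}$. For $j\in\mathbb Z$, let $g_{b^j}$ be given by Step 1 with $\eta=\eps b^{j-1}$. For $b^j\leq u\leq b^{j+1}$, define $g_u$ by interpolating between $g_{b^j}$ and $g_{b^{j+1}}$ affinely in $\log u$. Each $g_u$ is $(\lambda+\eps)$-Lipschitz and satisfies \eqref{eq:near} with $\eta=\eps u$. If $d(x,S)\leq u$ and $b^j\leq u\leq b^{j+1}$, then \eqref{eq:near} gives
\[
\|g_{b^{j+1}}(x)-g_{b^j}(x)\|\leq2(3+\eps)u+2\eps u\leq10u .
\]
Therefore, for $x\in K\setminus S$, the curve $u\mapsto g_u(x)$ has speed at most $10/\log b=\eps$ on $[d(x,S),\infty)$.

Define $G=\delta$ on $S$ and $G(x)=g_{d(x,S)}(x)$ for $x\in K\setminus S$. For $x\in K\setminus S$ and $s\in S$ we have $\|G(x)-G(s)\|\leq(3+2\eps)d(x,s)$. For $x,y\in K\setminus S$ with $u=d(x,S)\leq v=d(y,S)$ we have
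\[
\|G(x)-G(y)\|\leq\|g_u(x)-g_v(x)\|+\|g_v(x)-g_v(y)\|\leq(\lambda+2\eps)d(x,y).
\]
The linear extension of $G$ is the required projection.
\end{proof}

We can now state the strengthening of Theorem \ref{thm:QR}.

\begin{theorem}\label{thm:positive}
Let $N$ be an infinite subset of a metric space $M$, and let $\kappa=\dens(N)$.
\begin{enumerate}
\item There is a closed set $S\supseteq N$ with $\dens(S)=\kappa$ which satisfies \textup{(a)} and \textup{(b)} of Proposition \ref{prop:upgrade} for every $\eps>0$.
\item For every infinite cardinal $\mu$ there is a closed set $S\supseteq N$ with $\dens(S)\leq\kappa^\mu$ such that, whenever $E\subseteq M$ and $|E|\leq\mu$, there is a $3$-Lipschitz retraction from $S\cup E$ onto $S$ which is an isometry on $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Theorem \ref{thm:QR} and Proposition \ref{prop:upgrade}.

For (2) we use a L\"owenheim--Skolem argument. Put $\nu=\kappa^\mu$, so that $\nu^\mu=\nu\geq2^\mu$. We construct increasing closed sets $S_\gamma$, $\gamma<\mu^+$, of cardinality at most $\nu$. We start with $S_0=\overline N$ and take closures of unions at limit steps. Given $S_\gamma$, call two families $(u_i)_{i<\mu}$ and $(v_i)_{i<\mu}$ in $M$ equivalent if $d(u_i,u_l)=d(v_i,v_l)$ for all $i,l$, and $u_i=v_i$ whenever one of these two points belongs to $S_\gamma$. There are at most $2^\mu\cdot\nu^\mu=\nu$ classes. Choose one representative of each class, add all of their points to $S_\gamma$, and let $S_{\gamma+1}$ be the closure of the resulting set.

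The set $S=\bigcup_{\gamma<\mu^+}S_\gamma$ has cardinality at most $\nu$, and it is closed because $\mu^+$ is regular and uncountable. Let $E\neq\emptyset$ have cardinality at most $\mu$. Adding countably many points of $S$ for each point of $E$, we may assume that $d(x,E\cap S)=d(x,S)$ for $x\in E$. Choose $\gamma$ with $E\cap S\subseteq S_\gamma$, write $E=\{u_i:i<\mu\}$, and let $(v_i)$ be the representative of $(u_i)$ chosen at step $\gamma$. Then $u_i\mapsto v_i$ is an isometry from $E$ into $S$ which fixes $E\cap S$. Lemma \ref{lem:three} with $\eta=0$ finishes the proof.
\end{proof}

A single example shows that both the constant and the cardinal are optimal.

\begin{example}\label{ex:sharp}
Let $\mu\leq\kappa$ be infinite cardinals and let $P=\mu\times\kappa$. We identify each function $a\colon\mu\to\kappa$ with its graph, a subset of $P$. For each such $a$ take a segment $I_a=[o,v_a]$ of length $2$, these segments having only the point $o$ in common, and let $H$ be their union. Join $v_a$ to each point of $a$ by an edge of length $1$. Let $M=H\cup P$ with the shortest path distance (the interiors of the edges are not part of $M$), and let $N=P\cup\{o\}$. Then $\dens(N)=\kappa$ and $d(H,P)=1$. Moreover,
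\begin{equation}\label{eq:far}
d(I_b,p)\geq3\qquad\text{whenever }p\in P\setminus b,
\end{equation}
because a path from $I_b$ to $p$ must arrive through some $v_c$ with $c\neq b$, and $d(I_b,v_c)\geq2$.

Let $S\supseteq N$ satisfy $\dens(S)<\kappa^\mu$. The sets $I_a\setminus\{o\}$ are open and pairwise disjoint, so $S$ misses one of them. For this $a$, let $E_0$ consist of seven equally spaced points of $I_a$, from $o$ to $v_a$. We claim that no map $r\colon E_0\cup a\to S$ which fixes $\{o\}\cup a$ has Lipschitz constant less than $3$. Indeed, such a map sends consecutive points of $E_0$ to points at distance less than $1$, so $r(v_a)\in H$. Thus $r(v_a)\in I_b$ for some $b\neq a$. For $p\in a\setminus b$, \eqref{eq:far} gives $d(r(v_a),r(p))\geq3=3d(v_a,p)$, a contradiction.

Taking $E=E_0\cup a$, we see that $\kappa^\mu$ cannot be lowered in Theorem \ref{thm:positive}(2). Taking $\mu=\kappa$, we see that for every $S\supseteq N$ of density $\kappa$ there is a finite set $E_0$ such that all retractions from $S\cup E_0$ onto $S$, almost isometric on $E_0$ or not, have Lipschitz constant at least $3$.
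\end{example}

\begin{remark}
Proposition \ref{prop:upgrade} applies to every member of the family of \cite[Theorem B]{CCS}. It also applies when $S$ is an almost isometric ideal in a Banach space \cite[Remark 3.3]{QR}. In that case, composing the projection in (b) with $\beta$ gives a Lipschitz retraction from $S\cup K$ onto $S$.
\end{remark}

\section{Well-founded amalgams}

Given an ordinal $\alpha\geq1$, let $\T_\alpha$ be the set of non-empty, finite, strictly decreasing sequences of ordinals less than $\alpha$, ordered by extension. We write $|t|$ for the length of $t$, $t|i$ for its initial segment of length $i$, and $t^\frown s$ for concatenation.

\begin{definition}\label{def:amalgam}
Let $W$ be a Banach space, let $W_0$ be a subspace, and let $(x_i)_{i\geq1}$ be a sequence in $W$ which is linearly independent modulo $W_0$. Put $W_n=W_0+\spn\{x_1,\dots,x_n\}$, and let $(u_t)$ be the canonical basis of $c_{00}(\T_\alpha)$. For $t\in\T_\alpha$ define $j_t\colon W_{|t|}\to W_0\oplus c_{00}(\T_\alpha)$ by
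\[
j_t\Big(w+\sum_{i\leq|t|}a_ix_i\Big)=w+\sum_{i\leq|t|}a_iu_{t|i}\qquad(w\in W_0).
\]
The \emph{amalgam of height $\alpha$} of $(W,W_0,(x_i))$ is the Banach space $Y$ obtained from the seminorm
\[
\|y\|=\inf\Big\{\sum_{l=1}^n\|z_l\|: y=\sum_{l=1}^nj_{t_l}z_l,\ t_l\in\T_\alpha,\ z_l\in W_{|t_l|}\Big\}
\]
on $W_0\oplus c_{00}(\T_\alpha)$ by dividing by the null vectors and completing.
\end{definition}

Note that $j_s$ extends $j_t$ whenever $s$ extends $t$. The linear map $\Sigma$ which fixes $W_0$ and sends $u_t$ to $x_{|t|}$ satisfies $\Sigma j_tz=z$. Hence it defines an operator $\Sigma\colon Y\to W$ with $\|\Sigma\|\leq1$. From $\|z\|=\|\Sigma j_tz\|\leq\|j_tz\|\leq\|z\|$ we see that every $j_t$ is an isometry. In particular, $W_0$ is a subspace of $Y$.

The absence of infinite branches in $\T_\alpha$ gives the following induction principle.

\begin{lemma}\label{lem:induction}
Let $\mathcal P$ be an isometric property of Banach spaces which holds for $\{0\}$, is stable under arbitrary $\ell_1$-sums, and passes from $Z/F$ to $Z$ whenever $\dim F\leq1$. Then $Y/W_0$ has $\mathcal P$ for every amalgam $Y$.
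\end{lemma}

\begin{proof}
For $A\subseteq\T_\alpha$, let $P_A\colon W_0\oplus c_{00}(\T_\alpha)\to c_{00}(A)$ be the coordinate projection. Let $Y_A$ be the Banach space obtained from the quotient seminorm
\[
\|y\|_A=\inf\Big\{\sum_l\|z_l\|:y=\sum_lP_Aj_{t_l}z_l\Big\}\qquad(y\in c_{00}(A)).
\]
Then $Y/W_0=Y_{\T_\alpha}$, and $Y_A/\mathbb Ru_t=Y_{A\setminus\{t\}}$ for $t\in A$, isometrically.

Suppose that $A$ is partitioned into sets $A_i$ so that no chain meets two of them. Each vector $P_Aj_tz$ is supported on a chain, hence on a single $A_i$. It follows that $\|y\|_A=\sum_i\|P_{A_i}y\|_{A_i}$, so $Y_A$ is the $\ell_1$-sum of the spaces $Y_{A_i}$.

Let $A(t)$ consist of $t$ and all of its extensions, and let $\xi$ be the last entry of $t$. By the above, $Y_{A(t)}/\mathbb Ru_t$ is the $\ell_1$-sum of the spaces $Y_{A(t^\frown\zeta)}$ with $\zeta<\xi$. By transfinite induction on $\xi$, every $Y_{A(t)}$ has $\mathcal P$. Finally, $Y_{\T_\alpha}$ is the $\ell_1$-sum of the spaces $Y_{A(t)}$ with $|t|=1$.
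\end{proof}

We will apply this to a variant of Kalton's property $\mathcal Q$ \cite{K07}. Since the induction is transfinite, we cannot afford to lose a constant at any step. For this reason we measure concentration by a radius instead of a diameter.

Fix a free ultrafilter on $\N$. In the next definition and lemma, all limits are taken along it. For a bounded function $\varphi\colon\N^k\to\mathbb R$ we write $\Lim_a\varphi(a)=\lim_{a_1}\cdots\lim_{a_k}\varphi(a_1,\dots,a_k)$. This is a limit along an ultrafilter on $\N^k$.

\begin{definition}
For a bounded map $g$ from $\N^k$ into a Banach space $Z$, put
\[
\rho(g)=\inf_{z\in Z}\Lim_a\|g(a)-z\|,\qquad
\Delta(g)=\lim_{a_1}\lim_{b_1}\cdots\lim_{a_k}\lim_{b_k}\|g(a)-g(b)\|.
\]
We say that $Z$ has \emph{property $Q(C)$} if $\rho(g)\leq C\Delta(g)$ for every $k$ and every such $g$.
\end{definition}

Only pairs with $a_1<b_1<\dots<a_k<b_k$ matter for $\Delta(g)$. By compactness, finite-dimensional spaces have $Q(0)$.

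\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item If a subspace $F$ of $Z$ has $Q(C')$ and $Z/F$ has $Q(C)$, then $Z$ has $Q(C+C'(1+2C))$.
\item Every $\ell_1$-sum of spaces with $Q(1)$ has $Q(1)$. In particular, $\ell_1$ has $Q(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g\colon\N^k\to Z$ be bounded and let $\eps>0$. Applying $Q(C)$ in the quotient, we find $z\in Z$ with $\Lim_ad(g(a)-z,F)\leq C\Delta(g)+\eps$. Choose $h(a)\in F$ with $\|g(a)-z-h(a)\|\leq d(g(a)-z,F)+\eps$. Then $h$ is bounded, and the triangle inequality gives
\[
\Delta(h)\leq\Delta(g)+2(C\Delta(g)+2\eps),\qquad\rho(g)\leq C\Delta(g)+2\eps+\rho(h).
\]
Since $\rho(h)\leq C'\Delta(h)$ and $\eps$ is arbitrary, (1) follows.

(2) We begin with a computation in $\ell_1$, in the spirit of the theory of stable spaces (cf.\ \cite{Ray}). Let $\phi\colon\N^k\to\ell_1$ be bounded, and let $c\in\ell_1$ be obtained by applying $\Lim_a$ to each coordinate of $\phi(a)$. We claim that
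\begin{equation}\label{eq:l1}
\Lim_a\|\phi(a)-c\|=\tfrac12\Delta(\phi).
\end{equation}
Put $\phi_k=\phi$, and let $\phi_{i-1}(a_1,\dots,a_{i-1})$ be the coordinatewise limit in $a_i$ of $\phi_i(a_1,\dots,a_i)$, so that $\phi_0=c$. We regard every $\phi_i$ as a function of $a\in\N^k$, and we set $d_i=\Lim_a\|\phi_i(a)-\phi_{i-1}(a)\|$. If a bounded sequence $(y_n)$ in $\ell_1$ has coordinatewise limit $y$, then
\[
\lim_n\|y_n-v\|=\|y-v\|+\lim_n\|y_n-y\|\qquad(v\in\ell_1).
\]
We apply this identity to each limit in turn, starting with the innermost one. This gives $\Lim_a\|\phi(a)-c\|=\sum_id_i$ and $\Delta(\phi)=2\sum_id_i$, which proves \eqref{eq:l1}.

Now let $g$ be a bounded map from $\N^k$ into an $\ell_1$-sum of spaces with $Q(1)$. Only countably many summands are involved, so we may write $g=(g_j)_{j\in\N}$. The numbers $c_j=\Lim_a\|g_j(a)\|$ are summable. Fix $n$, and put $g^{>n}=(g_j)_{j>n}$ and $\phi(a)=(\|g_j(a)\|)_{j>n}$. Since $\Delta(\phi)\leq\Delta(g^{>n})$, \eqref{eq:l1} yields $\Lim_a\|g^{>n}(a)\|\leq\Delta(g^{>n})+\sum_{j>n}c_j$. Therefore
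\[
\rho(g)\leq\sum_{j\leq n}\rho(g_j)+\Lim_a\|g^{>n}(a)\|
\leq\sum_{j\leq n}\Delta(g_j)+\Delta(g^{>n})+\sum_{j>n}c_j=\Delta(g)+\sum_{j>n}c_j .
\]
As $n$ is arbitrary, $\rho(g)\leq\Delta(g)$.
\end{proof}

\begin{corollary}\label{cor:Q}
Let $Y$ be an amalgam of any height. Then $Y/W_0$ has the Schur property and $Q(1)$. If $W_0$ has $Q(m)$, then $Y$ has $Q(1+3m)$.
\end{corollary}

\begin{proof}
The Schur property satisfies the hypotheses of Lemma \ref{lem:induction}. So does $Q(1)$, by Lemma \ref{lem:Q}(2) and by Lemma \ref{lem:Q}(1) with $C'=0$. The last assertion is Lemma \ref{lem:Q}(1) with $C=1$ and $C'=m$.
\end{proof}

On the other hand, when it is mapped into a space of small density, a tree of large rank behaves as if it had an infinite branch. This is the usual boundedness argument for ordinal indices (cf.\ \cite{Bou}).

\begin{lemma}\label{lem:branch}
Let $\kappa$ be an infinite cardinal, let $S$ be a complete metric space with $\dens(S)\leq\kappa$, and let $D_1\subseteq D_2\subseteq\cdots$ be finite sets. Suppose that maps $g_t\colon D_{|t|}\to S$, $t\in\T_{\kappa^+}$, are given so that $g_s$ extends $g_t$ whenever $s$ extends $t$. Then there are $t_n\in\T_{\kappa^+}$ with $|t_n|=n$ such that the sequence $(g_{t_n}(x))_n$, which is defined for large $n$, converges for every $x\in\bigcup_nD_n$.
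\end{lemma}

\begin{proof}
Call a subset of $\T_{\kappa^+}$ \emph{large} if the last entries of its members are unbounded in $\kappa^+$. The sequences of length one form a large set, and so do the one-step extensions of the members of a large set. Since $\kappa^+$ is regular, whenever a large set is a union of at most $\kappa$ sets, one of them is large.

The space $S^{D_n}$, with the supremum distance, is covered by at most $\kappa$ sets of diameter at most $2^{-n}$. Hence we can choose inductively large sets $A_n$ of sequences of length $n$ such that every member of $A_{n+1}$ extends a member of $A_n$, and $\{g_t:t\in A_n\}$ has diameter at most $2^{-n}$. Pick any $t_n\in A_n$. If $m\geq n$, then $t_m|n\in A_n$, so $d(g_{t_m}(x),g_{t_n}(x))\leq2^{-n}$ for all $x\in D_n$.
\end{proof}

\section{Non-existence of small retracts in Banach spaces}

\subsection{Uniform retracts}

We are ready to prove the main result.

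\begin{theorem}\label{thm:uniform}
Let $\kappa$ be an infinite cardinal. There are a Banach space $Y$ with $\dens(Y)=\kappa^+$ and a separable subspace $N$ of $Y$ such that every uniformly continuous map $f\colon B_Y\to Y$ which fixes $B_N$ satisfies $\dens(f(B_Y))=\kappa^+$.
\end{theorem}

\begin{proof}
Let $W=\ell_1\oplus_\infty c_0$, and denote by $(e_i)$ the unit vectors of both summands. Let $q\colon\ell_1\to c_0$ be the norm-one operator given by $qe_i=e_1+\dots+e_i$. For $m\in\N$ put
\[
N_m=\{(y/m,qy):y\in\ell_1\}\subseteq W .
\]
Since $\|y\|/m\leq\|(y/m,qy)\|\leq\|y\|$ and $\ell_1$ has $Q(1)$, the space $N_m$ is closed and has $Q(m)$. The vectors $x_i=(0,e_i)$ are linearly independent modulo $N_m$. Let $Y_m$ be the amalgam of height $\kappa^+$ of $(W,N_m,(x_i))$. By Corollary \ref{cor:Q}, $Y_m$ has $Q(1+3m)$. Define
\[
Y=\Big(\bigoplus_mY_m\Big)_{\ell_1},\qquad N=\Big(\bigoplus_mN_m\Big)_{\ell_1}.
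\]
Then $N$ is separable and $\dens(Y)\leq\kappa^+$.

Suppose that $f\colon B_Y\to Y$ is uniformly continuous, fixes $B_N$ and has range of density at most $\kappa$. Let $\omega_f(\theta)=\sup\{\|f(x)-f(y)\|:\|x-y\|\leq\theta\}$. Choose first $m$ and then $k$ so that
\begin{equation}\label{eq:choice}
\omega_f(1/m)\leq\tfrac14,\qquad(1+3m)\,\omega_f(1/k)<\tfrac14 .
\end{equation}
Let $h\colon B_{Y_m}\to Y_m$ be the restriction of $f$ followed by the coordinate projection onto $Y_m$. Then $h$ fixes $B_{N_m}$, its modulus of continuity is at most $\omega_f$, and the closure $S$ of its range has density at most $\kappa$.

For $a\in\N^k$ put
\[
y_a=\frac1k\sum_{i=1}^ke_{a_i},\qquad p(a)=(0,qy_a)\in B_W,\qquad p'(a)=(y_a/m,qy_a)\in B_{N_m}.
\]
The $n$-th coordinate of $qy_a$ is $|\{i:a_i\geq n\}|/k$. Hence:
\begin{enumerate}
\item[(i)] $\|p(a)-p'(a)\|=1/m$ for every $a$;
\item[(ii)] $\|p(a)-p(b)\|=1/k$ if $a_1<b_1<\dots<a_k<b_k$;
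\item[(iii)] $\|p'(a)-p'(b)\|\geq1$ if $\max_ia_i<\min_ib_i$.
\end{enumerate}

Let $D_n=\{1,\dots,n\}^k$. For $a\in D_n$ we have $p(a)\in\spn\{x_1,\dots,x_n\}$. So we may define $g_t\colon D_{|t|}\to S$ by $g_t(a)=h(j_tp(a))$ for $t\in\T_{\kappa^+}$. By Lemma \ref{lem:branch} there are nodes $t_n$ such that
\[
g(a)=\lim_{n\to\infty}h(j_{t_n}p(a))
\]
exists in $Y_m$ for every $a\in\N^k$.

Each $j_t$ is an isometry, and both $j_t$ and $h$ fix $p'(a)$. Thus (i) and \eqref{eq:choice} give $\|g(a)-p'(a)\|\leq1/4$, and in particular $g$ is bounded. By (iii), for every $z\in Y_m$,
\[
\|g(a)-z\|+\|g(b)-z\|\geq\|g(a)-g(b)\|\geq\tfrac12\qquad\text{if }\max_ia_i<\min_ib_i .
\]
Taking $\Lim_b$ and then $\Lim_a$, we get $\rho(g)\geq1/4$. On the other hand, (ii) gives $\Delta(g)\leq\omega_f(1/k)$. Since $Y_m$ has $Q(1+3m)$, \eqref{eq:choice} yields $\rho(g)<1/4$, a contradiction.

Finally, applying what we have proved to the identity of $B_Y$, we obtain $\dens(Y)=\kappa^+$.
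\end{proof}

The case $\kappa=\aleph_0$ of the next corollary answers (Q1) and (Q2).

\begin{corollary}
Let $\kappa$, $Y$ and $N$ be as in Theorem \ref{thm:uniform}.
\begin{enumerate}
\item No set $S$ with $N\subseteq S\subseteq Y$ and $\dens(S)\leq\kappa$ is a uniform retract of $Y$. In particular, no such set is a Lipschitz retract of $Y$.
\item The separable space $\F(N)$ is not contained in any complemented subspace of $\F(Y)$ of density at most $\kappa$. In particular, $\F(Y)$ fails the SCP.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate. If $P$ were a projection onto a subspace as in (2), then $\beta\circ P\circ\delta\colon Y\to Y$ would be a Lipschitz map which fixes $N$ and has range of density at most $\kappa$.
\end{proof}

Plichko spaces have the SCP, so $\F(Y)$ is also a Lipschitz-free space without the Plichko property, as sought in \cite[Section 5]{GMQ}.

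\subsection{Compact sets}

Our last result shows that Theorem \ref{thm:positive}(1) does not extend to all compact sets, even in a Banach space and with no control on the constants.

\begin{theorem}\label{thm:compact}
There are a Banach space $Y$ of density $\aleph_1$ and a set $N\subseteq Y$, consisting of $0$ and a null sequence, with the following property. For every separable set $S$ with $N\subseteq S\subseteq Y$ there is a compact convex set $K\supseteq N$ such that no Lipschitz map $K\to\overline{\spn}\,S$ fixes $N$. In particular, $S$ is not a Lipschitz retract of $S\cup K$, and $\F(S)$ is not complemented in $\F(S\cup K)$.
\end{theorem}

\begin{proof}
Let $X$ be a separable reflexive space given by Theorem \ref{thm:Sz}. Choose a linearly independent sequence $(x_i)$ with dense span in $X$ and $\sum_i\|x_i\|\leq1$. A bounded sequence of operators which converges to the identity at every $x_i$ does so uniformly on compact sets. Hence for every $L\in\N$ there are $n_L\in\N$ and $\eps_L\in(0,1)$ such that
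\begin{equation}\label{eq:CAP}
\max_{i\leq n_L}\|Ux_i-x_i\|>\eps_L\quad\text{for every compact operator $U\colon X\to X$ with $\|U\|\leq L$.}
\end{equation}

Let $Y$ be the amalgam of height $\omega_1+\omega$ of $(X,\{0\},(x_i))$. It has density at most $\aleph_1$, and it has the Schur property by Corollary \ref{cor:Q}. Consider the node $t_L=(\omega_1+(n_L-1),\dots,\omega_1+1,\omega_1)$, of length $n_L$, and put $w_i^L=j_{t_L}x_i$ for $i\leq n_L$. Let $A_L$ be a finite $\eps_L/(8L)$-dense subset of
\[
\Gamma_L=\Big\{\sum_{i\leq n_L}a_iw_i^L:0\leq a_i\leq1\Big\}\subseteq B_Y,
\]
and define $N=\{0\}\cup\bigcup_LL^{-1}A_L$.

Let $S\supseteq N$ be separable and put $Z=\overline{\spn}\,S$. For $\xi<\omega_1$, let $V_{L,\xi}$ be the closed span of the ranges of the maps $j_{t_L{}^\frown s}$, where $s$ runs over the strictly decreasing, possibly empty, sequences of ordinals less than $\xi$. These spaces are separable, they increase with $\xi$, and they are infinite-dimensional for $\xi\geq\omega$.

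\textbf{Step 1:} For every $L$ there is $\xi_L<\omega_1$ such that no operator $T\colon V_{L,\xi_L}\to Z$ satisfies
\begin{equation}\label{eq:T}
\|T\|\leq L\qquad\text{and}\qquad\|Tw_i^L-w_i^L\|\leq\eps_L\quad(i\leq n_L).
\end{equation}

Otherwise there is such an operator $T_\xi\colon V_{L,\xi}\to Z$ for every $\xi<\omega_1$. To each node $(\xi)^\frown s\in\T_{\omega_1}$ of length $l$ assign the restriction of $T_\xi\circ j_{t_L{}^\frown s}$ to $D_l=\{x_1,\dots,x_{n_L+l-1}\}$. Lemma \ref{lem:branch} gives a sequence of these operators which converges at every $x_i$. They have norm at most $L$, so their limit extends to an operator $R\colon X\to Z$ with $\|R\|\leq L$ and $\|Rx_i-w_i^L\|\leq\eps_L$ for $i\leq n_L$. Since $X$ is reflexive and $Y$ has the Schur property, $R$ is compact. As $\Sigma w_i^L=x_i$, the operator $U=\Sigma R$ contradicts \eqref{eq:CAP}.

\textbf{Step 2:} We construct $K$.

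We may assume that $\xi_L\geq\omega$. Extend $(w_i^L)_{i\leq n_L}$ to a linearly independent sequence $(w_i^L)_{i\in\N}$ with dense span in $V_{L,\xi_L}$ and $2L\sum_{i>n_L}\|w_i^L\|\leq\eps_L/2$. The set $K_L=\{\sum_ia_iw_i^L:0\leq a_i\leq1\}$ is compact and contained in $2B_Y$. Therefore the closed convex hull $K$ of $\bigcup_LL^{-1}K_L$ is compact, and it contains $N$.

Suppose that $f\colon K\to Z$ fixes $N$ and is $L$-Lipschitz for some $L\in\N$. The map $h(y)=Lf(y/L)$ is $L$-Lipschitz on $K_L$ and fixes $A_L$. Hence
\[
\|h(w)-w\|\leq(L+1)\frac{\eps_L}{8L}\leq\frac{\eps_L}4\qquad(w\in\Gamma_L).
\]
It follows that $h(w+w_i^L)-h(w)$ is within distance $\eps_L/2$ of $w_i^L$ whenever $w,w+w_i^L\in\Gamma_L$. Lemma \ref{lem:GK} now provides an operator $T\colon V_{L,\xi_L}\to Z$ satisfying \eqref{eq:T}, contrary to Step 1.

This proves the main assertion, which also shows that $Y$ is not separable. Finally, a projection $P$ from $\F(S\cup K)$ onto $\F(S)$ would give the Lipschitz map $\beta\circ P\circ\delta\colon K\to Z$, which fixes $N$.
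\end{proof}

We close with two remarks.

\begin{remark}
Let $Y$ and $N$ be as in Theorem \ref{thm:uniform}, and let $S\supseteq N$ be any separable almost isometric ideal in $Y$; such ideals exist by \cite{Abr}. There is a norm-one operator $Y\to S^{**}$ which fixes $S$ (see \cite[Theorem 2.1]{QR}). Consequently, $B_S$ is not a uniform retract of $B_{S^{**}}$. Thus the phenomenon found by Su\'arez \cite{Sua} occurs in every sufficiently large separable almost isometric ideal of $Y$.
\end{remark}

\begin{remark}
Uniform continuity cannot be relaxed to continuity in Theorem \ref{thm:uniform}, since every subspace of a Banach space is a continuous retract by the Bartle--Graves theorem. The set $N$ in Theorem \ref{thm:compact} cannot be finite, since finite-dimensional subspaces are complemented. We do not know whether there is a non-separable Banach space in which no infinite-dimensional separable subspace at all is a Lipschitz retract. This would be the Banach space counterpart of \cite{HQ2}.
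\end{remark}

\end{document}
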